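\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\D{\mathbb D}
\def\cS{\mathcal S}\def\cH{\mathcal H}\def\cG{\mathcal G}
\def\cT{\mathcal T}\def\cC{\mathcal C}\def\M{\mathfrak M}
\def\m{\mathfrak m}\def\e{\mathbf e}
\def\rate{\operatorname{rate}}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title{On summation and composition of transseries solutions of analytic ODE's}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper deals with the real transseries that solve analytic systems of
ordinary differential equations. No condition is imposed on the rank, on
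resonances, or on the number of nested exponentials and logarithms. We show
that each such transseries has a canonical sum, which is the germ of a real
analytic function at $+\infty$. Summation preserves the field operations, the
order, differentiation, exponentiation and {\em composition}.

In particular, the differentially algebraic transseries are isomorphic,
composition included, to a Hardy field of analytic germs. Such an isomorphism
is predicted by \'Ecalle's theory of analyzable functions, and it is the
conclusion of a conjecture of Aschenbrenner, van den Dries and van der Hoeven.

The sum is characterized without reference to an equation. At each scale $z$
we define two derivations, which detect the terms $e^{-\omega z}$ of a
function from the two sides of the real axis. We require their mean to vanish
on the sum whenever the transseries has no such terms. For the formal power
series solution of a nonresonant system of rank one, this rule gives Costin's
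balanced Borel sum.

\subsection{General setting}

Let $\T$ be the ordered differential field of real grid-based transseries in
$x\to+\infty$ \cite{Ec,vdH1}. It is closed under $\exp$, $\log$, integration,
composition and compositional inversion. We write $f\prec g$ for $f=o(g)$,
$f\preceq g$ for $f=O(g)$, and $f\asymp g$ for $f\preceq g\preceq f$. A
transseries is {\em purely infinite} if all its monomials are $\succ1$.

For a finite tuple $Y$ of infinitesimal transseries, let $\R\{Y\}$ be the ring
of values at $Y$ of real convergent power series. Its fraction field is closed
under differentiation exactly when $Y$ solves a system
\begin{equation}\label{ode}
Q(Y)\,Y'=P(Y),\qquad Q(Y)\ne0,
\end{equation}
with $P,Q$ real analytic at the origin and $Q$ scalar. Let $\D\subset\T$ be the
union of these differential fields.

Nonautonomous systems are covered by putting $1/x$ among the components of
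$Y$. Thus $\D$ contains the components of every infinitesimal solution in $\T$
of $y'=x^rf(1/x,y)$, for any $r$ and any real analytic $f$. It also contains
the field $\T^{\rm da}$ of differentially algebraic transseries, and it is
closed under all the operations listed above (Lemma~\ref{formal}).

\subsubsection{Notes on summation and Hardy fields}

Formal power series solutions of analytic systems are multisummable
\cite{Br,RS}. When the real axis is a singular direction, this produces two
complex sums and no real one. \'Ecalle's remedy is to average analytic
continuations in the Borel plane \cite{Ec,EM}. Costin \cite{Co} gave a complete
summation theory of this kind for nonresonant systems of rank one, as a case of
the general belief that functions of natural origin are analyzable.

For arbitrary equations, the conjecture in \cite[\S3]{ADH2} is that
accelero-summation, with \'Ecalle's organic average, gives a
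composition-preserving isomorphism of $\T^{\rm da}$ onto an analytic Hardy
field. (A Hardy field is a field of real germs closed under differentiation.)
Much is known if composition is dropped. Van der Hoeven \cite{vdH2} embedded
$\T^{\rm da}$ in a Hardy field. Maximal Hardy fields have the intermediate
value property for differential polynomials \cite{ADH3}, and all transseries
embed in an analytic Hardy field \cite{AD}. These embeddings involve arbitrary
choices of exponentially small terms, and such choices can already conflict
with the substitution $x\mapsto2x$; see the example of Euler's equation in
\cite{RSS}. Conversely, the Hardy fields of o-minimal structures, such as those
of \cite{DMM,DS,Sp}, are closed under composition, but to our knowledge none has
been shown to have the intermediate value property.

We construct the predicted isomorphism, on the larger field $\D$, without
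using acceleration integrals. We expect it to agree with organic
accelero-summation, but this identification is not proved here. Nor do we treat
transseries outside $\D$, such as general return maps of polycycles.

Several ingredients have antecedents. The slight changes of variable in
(\ref{half}) and the use of Denjoy classes follow \'Ecalle's pseudodecelerations
and cohesive functions \cite{Ec}; compare also the standard domains of
\cite{Il}. Lemma~\ref{watson} is a form of the relative Watson lemma \cite{MR}.
The balancing rule is modelled on the averages of \cite{EM,Co}. The formal
theory is that of \cite{vdH1}, and fixed point arguments based on a factorized
linear part are used in \cite{vdH2,ADH3}.

\subsection{Further notations and conventions}\label{notation}

A {\em scale} is a real germ $z$ increasing to $+\infty$. The definitions below
are made in the variable $z$. A germ $f(x)$ has a property {\em at the scale}
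$z(x)$ if $f\circ z^{-1}$ has it. Put
\[
\tau=\ell_1=\log z,\quad \ell_{n+1}=\log\ell_n,\quad
\theta_n=\frac1{\ell_1\cdots\ell_n},\quad \nu_n=\frac{\theta_n}{\ell_n}.
\]
Then $\theta_n=d\ell_{n+1}/d\tau$ is not integrable in $\tau$, while
$\nu_n=-d(1/\ell_n)/d\tau$ is. By a {\em half-plane} we mean a set
\begin{equation}\label{half}
H=\{|z|\ \text{large},\ |\arg z|<3\pi/4,\ \Re Z\ge R\},\qquad
Z=z\exp(-1/\ell_n+i\vartheta),
\end{equation}
where the {\em tilt} $\vartheta$ is $0$, $\theta_{n'}$ or $-\theta_{n'}$. The
numbers $n$ and (if present) $n'$ are its {\em indices}. The constant $R$ may
always be increased. The two halves of the boundary are the {\em edges}.

Let $\cG$ be the algebra of smooth complex germs on the real axis which, with
all their derivatives, are $O(e^{\epsilon z})$ for every $\epsilon>0$. For
$f\in\cG$ let
\[
\rate f=\sup\{c\in\R: f=O(e^{-cz})\}\in[0,\infty].
\]
Call $f$ {\em flat} if its rate is infinite. By interpolation,
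$\rate f'\ge\rate f$. By the usual cut-off construction, a series whose terms
have rates tending to $\infty$ has an asymptotic sum in $\cG$, unique modulo
flat germs.

A germ $f\in\cG$ is {\em approximable to order $N$ on $H$} if
$\rate(f-F)\ge N$ for some $F$ which is holomorphic on $H$ and tends to $0$ at
infinity. We define the following classes.
\begin{itemize}
\item $f\in E_0$ if, for every $N$, it is approximable to order $N$ on all
half-planes of tilt $0$ and sufficiently large index.
\item $f\in L_0^\pm$ if $f\in E_0$ and the same holds for all half-planes of
tilt $\pm\theta_{n'}$ and sufficiently large indices. We put
$L^\pm=\bigcup_m e^{z/\ell_m}L_0^\pm$.
\item $f\in\cT^\pm$ if $f\in\cG$ has an asymptotic expansion
\begin{equation}\label{lateral}
f\sim\sum_{\omega\in\Omega}e^{-\omega z}f_\omega,\qquad f_\omega\in L^\pm,
\end{equation}
with $\Omega\subset[0,\infty)$ closed and discrete. It is {\em small} if
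$f_0\in L_0^\pm$.
\end{itemize}
The $f_\omega$ are unique modulo flat germs (Proposition~\ref{deriv}). So we can
define, modulo flat germs,
\[
D^\pm f\sim\sum_\omega\omega e^{-\omega z}f_\omega,\qquad D=\tfrac12(D^++D^-).
\]
A germ $f$ is {\bf balanced} if $f\in\cT^+\cap\cT^-$ and $Df$ is flat.

For instance, let $f=e^{-z}({\rm Ei}(z)+c)$. Its two expansions consist of a
lateral Borel sum of $\sum n!z^{-n-1}$ and the term $(c\pm i\pi)e^{-z}$. Hence
$Df=ce^{-z}$, and $f$ is balanced only for $c=0$.

\subsection{Main results}

(a) {\em Summation.}

\begin{Theorem}\label{main}
There is a unique map $\cS$ from $\D$ to germs of real analytic functions at
$+\infty$ with the following properties.

(i) $\cS$ is an embedding of ordered differential fields which fixes $\R$ and $x$.

(ii) $\cS$ commutes with $\exp$ and with substitution of infinitesimals in
convergent power series.

(iii) Let $z\in\D$ be a monomial, $z\succ1$. If $\log\m\prec z$ for all
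monomials $\m$ of $f\in\D$, then $\cS f$ is balanced at the scale $\cS z$.
\end{Theorem}

Thus for every solution $Y$ of (\ref{ode}) in $\T$, $\cS Y$ is an actual
solution, and it does not depend on which system for $Y$ is used.

\medskip\noindent
(b) {\em Composition.}

\begin{Theorem}\label{comp}
For all $f,g\in\D$ with $g$ positive and infinite,
\[
\cS(f\circ g)=\cS f\circ\cS g .
\]
\end{Theorem}

\begin{Corollary}\label{hardy}
$\cS\D$ and $\cS\T^{\rm da}$ are analytic Hardy fields closed under $\exp$,
$\log$, integration, composition and compositional inversion. Both have the
intermediate value property for differential polynomials.
\end{Corollary}

So any expression built from sums by these operations either vanishes
identically near $+\infty$ or has no large zeros, and its transseries decides
which.

\medskip\noindent
(c) {\em Connection with balanced Borel summation.}

\begin{Remark}\label{costin}
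Consider a real system satisfying the assumptions of \cite{Co}, with
$\lambda_1=1$, and let $\tilde y_0$ be its formal power series solution. Then
$\cS\tilde y_0$ is the balanced Borel sum of $\tilde y_0$.
\end{Remark}

\section{Proofs and further results}

In \S\ref{tech} we work at one scale $z$, modulo $e^{-Nz}$. In \S\ref{proofs} we
combine the scales, by induction on the number of exponentials needed to write
a transseries. Two lemmas of function theory are proved in the Appendix.

The idea is the following. Two solutions with the same expansion differ, to
leading order, by some $Ce^{-\zeta}$, and $C$ has to be chosen at the scale
$z\asymp\Re\zeta$. If $e^{-\zeta}$ oscillates appreciably, only one value of $C$
allows approximation on a half-plane. Otherwise all values do, and $Dy=0$
selects one. Since the sum is then rigid, Theorem~\ref{comp} comes down to a
chain rule for $D$. The tilts have to tend to zero because scales as close as
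$x$ and $x\log x$ can occur in the same equation.

\subsection{Technical constructions and results}\label{tech}

\subsubsection{Regular germs}

Fix a scale $z$ and a real closed Hardy field $\cH\supset\R(\tau)$ of analytic
germs. We assume that $\cH$ contains the solutions near $+\infty$ of equations
$y'=A(y)$, $A\in\cH[y]$. It is then closed under integration, $\exp$, $\log$,
$\arctan$, and sines of bounded germs. We also assume that each $h\succ1$ in
$\cH$ dominates some $\ell_n$. Applying this to $\int|h|$, or to the reciprocal
of its tail, we get from l'H\^opital's rule, for $h\in\cH$ and all large $n$,
\begin{equation}\label{gap}
h\prec\nu_n\ \text{ if }\int^\infty|h|\,d\tau<\infty,\qquad
h\succ\theta_n\ \text{ otherwise.}
\end{equation}
In this subsection a prime means $d/d\tau$. A property holds {\em on strips} if,
for every $K$, it holds for $|\Im\tau|<K$ and $\Re\tau$ large.

\begin{Lemma}\label{strip}
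Let $f\in\cH[i]$ be holomorphic and bounded on strips. Then
$f^{(j)}=O(\tau^{-j})$ on strips, so that for bounded $s$ and every $m$
\begin{equation}\label{taylor}
f(\tau+s)=\sum_{j<m}f^{(j)}(\tau)s^j/j!+O(\tau^{-m}).
\end{equation}
If $|f|\ge\tau^{-C}$ on the real axis for some $C$, then $f(\tau+s)\sim f(\tau)$.
Otherwise $f=O(\tau^{-m})$ on strips for every $m$.
\end{Lemma}

\begin{proof}
On the real axis $f^{(j)}=O(\tau^{-j})$ by l'H\^opital's rule. The two-constants
theorem gives $f^{(j)}=O(\tau^{-j/2})$ on strips, and Taylor's formula of high
order then gives $O(\tau^{-j})$. On the real axis, $f^{(j)}=O(f\tau^{-j})$ in the
first case, and $f^{(j)}=O(\tau^{-m})$ for all $m$ in the second. Now use
(\ref{taylor}).
\end{proof}

A nonzero $\zeta\in\cH[i]$ is {\em regular} if it is holomorphic on strips and
$\zeta(\tau+s)/\zeta(\tau)\to e^{rs}$ locally uniformly in $s\in\C$, for some
$r\in\R$. Lemma~\ref{strip} then applies to $(\log\zeta)'$. A sum of regular
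germs of different orders of magnitude is regular.

\begin{Lemma}\label{slow}
(i) Let $\xi>0$ be regular, $1\prec\xi\prec z$, and let $H$ have large indices.
Then $\Re\xi\to+\infty$ on $H$. Moreover $\xi$ maps $H$, near infinity, into any
given half-plane of tilt $0$ at the scale $\xi$. If $\xi\succeq\tau$ and
$\delta>0$, then $e^{-\delta\xi}d\xi/dz=O(|z|^{-1-c})$ on $H$ for some $c>0$.

(ii) Let $H$ have indices $>m+1$. If $\epsilon=O(1/\ell_m)$ and
$\Im\epsilon=O(\nu_m)$ on $H$, then $\exp(z\epsilon-z/\ell_{m+1})\to0$ on $H$.
In particular $e^\xi\in L^+\cap L^-$ for every real regular $\xi\prec z$.
\end{Lemma}

\begin{proof}
(i) The germ $\mu=1-(\log\xi)'$ is positive and not integrable, so
$\mu\succ\theta_n$ for large $n$. By (\ref{taylor}),
\begin{equation}\label{arg}
\arg\xi(\tau+i\phi)=(1-\mu(\tau))\phi+O(\tau^{-2}).
\end{equation}
Hence $|\arg\xi|\le\pi/2-\mu$ on $H$. Either $\mu\asymp1$ and $\Re\xi\asymp|\xi|$,
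or $\mu\to0$, $\log\xi\sim\log z$ and $\Re\xi=|z|^{1-o(1)}$. The assertions follow
in both cases.

(ii) Formula (\ref{arg}) gives
$\Re(z/\ell_{m+1})\asymp|\Re z|/|\ell_{m+1}|+|\nu_{m+1}z|$ on $H$, and this
dominates $\Re(z\epsilon)$. For the last claim take $\epsilon=\xi/z$ and use
(\ref{gap}) and Lemma~\ref{strip}.
\end{proof}

An edge of a half-plane is a curve
\begin{equation}\label{edge}
\Im\tau=\pm(\pi/2+\gamma(\Re\tau)),\qquad \nu_{n_0}\preceq\gamma\preceq\theta_{n_0},
\end{equation}
where $n_0$ is smaller than the indices. We have $\gamma>0$ on the lower edge if
$\vartheta>0$ and on the upper edge if $\vartheta<0$. On all other edges $\gamma<0$.

\begin{Lemma}\label{lines}
Let $\zeta$ be regular, $\tau\preceq\zeta\preceq z$.

(i) If $n_0$ is large, then along each continuous curve (\ref{edge}) $\Re\zeta$
either tends to $+\infty$ or is bounded above. Which case occurs depends only on
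the sign $\pm$ and the sign of $\gamma$.

(ii) Suppose $\Re\zeta\succeq\tau$ on the real axis. If the indices of $H$, and
then $R$, are large, $\Re\zeta$ has at most one critical point on the line
$\Re Z=R$. It is a minimum if $\Re\zeta\to+\infty$ on the real axis, and a
maximum if $\Re\zeta\to-\infty$.
\end{Lemma}

The proof is in \S\ref{app1}. An {\em exponent} is a smooth germ $\zeta$ of one of
two kinds. It is {\em moderate} if it is zero, or regular and $O(z)$. It is
{\em fast} if $\zeta\succ z$ and $\zeta$ differs by $o(1)$ from an element of
$\cH[i]$.

\begin{Lemma}\label{lind}
Let $\zeta$ be an exponent with $\Re\zeta=O(z)$, and let $C\ne0$.

(i) Let $\Delta$ be holomorphic on the intersection $U$ of two half-planes and
tend to $0$ at infinity. If $\Delta\sim Ce^{-\zeta}$ on the real axis, then $\zeta$
is moderate and $\Re\zeta$ is unbounded above on both edges of $U$.

(ii) If $f\in E_0$, $f\sim Ce^{-\zeta}$ and $\Re\zeta\sim\omega z$ with $\omega>0$,
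then $\zeta$ is moderate and $e^{\omega z-\zeta}\in L^+\cap L^-$.
\end{Lemma}

\begin{proof}
(i) Suppose $\zeta$ is fast. The function $\Delta(z)+\overline{\Delta(\bar z)}$ is
bounded in a sector, and its modulus exceeds $e^{-cX}$ somewhere in $[X,1.1X]$.
By Jensen's formula it has $O(X)$ zeros in this interval. This contradicts
$\Im\zeta\succ z$.

Suppose next that $\Re\zeta$ is bounded above on an edge. Then $e^\zeta\Delta$ tends
to $0$ there and to $C$ on the real axis. In between it has exponential type, so
it is bounded by the Phragm\'en--Lindel\"of principle. Lindel\"of's theorem on
asymptotic values gives $C=0$.

(ii) Apply (i) to approximants of order $N>\omega$. Let $\epsilon=\zeta/z-\omega$.
For some $m$ we have $\epsilon'=O(\nu_m)$ on strips. On the edges
$\Re z=O(\nu_nz)$ and
\[
\Re\zeta=(\omega+o(1))\Re z-\Im z\,\Im\epsilon .
\]
If $\Im\epsilon\succ\theta_n$ on the real axis, this tends to $-\infty$ on one edge.
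So (\ref{gap}) shows that $\pm\epsilon$ satisfy the hypotheses of
Lemma~\ref{slow}(ii).
\end{proof}

\subsubsection{Lateral expansions}

By Lemma~\ref{slow} and Cauchy's estimates, $L^\pm$ and $\cT^\pm$ are algebras
closed under $d/dz$. Complex conjugation exchanges the signs. Also
$e^{-\omega z}L^\pm\subset E_0$ for $\omega>0$, because
$\Re(z/\ell_m)=o(\Re z)$ on a half-plane of tilt $0$ and index $>m$.

\begin{Lemma}\label{watson}
An element of $L^\pm$ of positive rate is flat.
\end{Lemma}

The proof is in \S\ref{app2}. Identities involving $D^\pm$ are always understood
modulo flat germs.

\begin{Proposition}\label{deriv}
(i) In (\ref{lateral}), $f_\omega$ is flat for $\omega<\rate f$. Hence the expansion
is unique, and $D^\pm$ is a derivation commuting with $d/dz$.

(ii) $D^\pm f$ has positive rate and lies in $E_0$. Small elements lie in $E_0$. A
convergent series without constant term, evaluated at small elements, is small,
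and $D^\pm$ acts on it by the chain rule.

(iii) If $0<\omega=\rate f<\infty$, then $\rate(D^\pm f-\omega f)>\omega$. In
particular a balanced germ of positive rate is flat.
\end{Proposition}

\begin{proof}
For (i), apply Lemma~\ref{watson} to the first nonflat coefficient. For (ii), use
$e^{-\omega z}L^\pm\subset E_0$, and expand the convergent series about the terms
$f_0$. Part (iii) follows from (i).
\end{proof}

\begin{Lemma}\label{chain}
Let $g\in\cT^\pm$ be real, with $g/z\to c>0$. Suppose that for some $m$ the germ
$h=\nu_m^{-1}\,d(g/z)/d\tau$ is a small element of $\cT^\pm$. If $f\in\cT^\pm$,
then $f\circ g\in\cT^\pm$ and
\[
D^\pm(f\circ g)=c\,(D^\pm f)\circ g+\Big(\frac{df}{dz}\circ g\Big)D^\pm g .
\]
\end{Lemma}

\begin{proof}
We have $g_0/z=c-\int_\tau^\infty\nu_mh_0\,d\tau$. Replace $h_0$ by an approximant of
order $N$ on a half-plane. This gives a holomorphic $\hat g$ with
$\rate(g_0-\hat g)\ge N$. On the real axis $\Im\hat g$ has positive rate. Integrating
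along the arcs $|z|=$ const, we find
\[
\hat g/z-c=O(1/\ell_m),\qquad \Im(\hat g/z)=O(\nu_m).
\]
So for $n>m$, $\hat g$ maps the half-plane with data $(n+1,\vartheta)$, near infinity,
into the one with data $(n,\vartheta)$.

For $\varphi\in L^\pm$ let $\varphi[g_0]$ be an asymptotic sum of
$\sum_j\varphi^{(j)}(g)(g_0-g)^j/j!$. It is approximated to any order by composing
approximants of $\varphi$ with functions $\hat g$. Lemma~\ref{slow}(ii) bounds the
factors $\exp(\hat g/\ell_m(\hat g))$ and $e^{\omega(cz-\hat g)}$. Therefore
$\varphi[g_0]$ and $e^{\omega(cz-g_0)}$ belong to $L^\pm$. Now
\[
(e^{-\omega z}\varphi)\circ g\sim e^{-c\omega z}\,e^{\omega(cz-g_0)}\,e^{-\omega(g-g_0)}
\sum_j\varphi^{(j)}[g_0]\frac{(g-g_0)^j}{j!}.
\]
This lies in $\cT^\pm$. Apply $D^\pm$ term by term and sum over $\omega$.
\end{proof}

\subsubsection{Systems at one scale}

Let $t>0$ be regular with $\tau\preceq t\prec z$, and let $\delta>0$. Consider
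\begin{equation}\label{sys}
\frac{dv_j}{dz}+a_jv_j=w\,G_j(u,v),\qquad a_j=\frac{d\zeta_j}{dz},\quad
w=e^{-\delta t}\frac{dt}{dz}.
\end{equation}
The $G_j$ are convergent power series at the origin, $u$ is a tuple of germs in
$\cG$ tending to $0$, and the $\zeta_j$ are exponents with $a_j\in\cG$. We assume that
all real linear combinations of $z$, $t$ and the moderate $\zeta_j$ are moderate.
If $\cC$ is one of $E_0$, $L_0^+$, $L_0^-$, we call (\ref{sys}) a {\em $\cC$-system}
when $u$, and $1/a_j$ for each fast $\zeta_j$, belong to $\cC$.

A {\em solution} will always tend to $0$ on the real axis. Two standard facts will
be used.

\smallskip
(R1) {\em If $V\in\cG$ tends to $0$ and satisfies (\ref{sys}) up to an error of rate
$\ge N>0$, there is a solution $y$ with $\rate(y-V)\ge N$.}
Indeed, for $0<N'<N$ put $y=V+e^{-N'z}v$. Each $\Re\zeta_j-N'z$ is monotone up to
$o(1)$. Integrating the $j$-th equation from a large point or from $\infty$, according
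to the direction of monotonicity, gives a contraction for bounded $v$. By (R2), the
solutions obtained for $N'$ close to $N$ differ by germs of rate $\ge N$.

\smallskip
(R2) The difference $\Delta$ of two solutions satisfies a linear system whose matrix
is $-{\rm diag}(a_j)$ plus an integrable one. By Levinson's theorem
\cite[\S1.3]{Ea} such a system has a basis of solutions $e^{-\zeta_j}(\e_j+o(1))$, where
$\e_j$ is the $j$-th unit vector. Expand $\Delta\ne0$ in this basis, with coefficients
$C_j$. Among the $j$ with $C_j\ne0$, call {\em leading} those for which $e^{-\zeta_j}$
has the largest order of magnitude. For these, $\Delta_j\sim C_je^{-\zeta_j}$.
Subtracting from $\Delta$ any vector $e^{-\zeta_j}(C_j\e_j+o(1))$ {\em cancels} $j$:
either fewer leading indices remain, or the order of magnitude drops. So any
sequence of cancellations is finite.

\smallskip
Two substitutions preserve the form (\ref{sys}).

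(S1) $v=e^{-\delta't}\tilde v$, with $0<\delta'<\delta$. The new exponents are
$\zeta_j-\delta't$. For all but finitely many $\delta'$ their real parts are $\succeq t$.

(S2) $v=y+e^{-\zeta_j}(C\e_j+\tilde v)$, where $y$ is a solution, $\zeta_j$ is moderate
and $e^{-\zeta_j}\to0$. The new exponents are $\zeta_k-\zeta_j$, and $u$ is replaced by
$(u,y,e^{-\zeta_j})$.

\begin{Lemma}\label{fixed}
Let the indices of $H$ be large, in terms of $\delta$, $t$ and the moderate exponents.
Suppose that $u$, and $1/a_j$ for fast $\zeta_j$, are approximable to order $N$ on $H$.
Then so is some solution of (\ref{sys}).
\end{Lemma}

\begin{proof}
After (S1) we may assume $\Re\zeta_j\succeq t$, and by (R1) it suffices to find a small
bounded holomorphic $V$ on $H$ satisfying the system up to rate $N$. Replace $u$ and
the fast $1/a_j$ by approximants $U$ and $\eta_j$. We use the sup norm on $H$ and let
$R\to\infty$.

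{\em Moderate exponents.} Let $\zeta=\zeta_j$ and let $g$ be bounded and holomorphic.
Put $T_jg=e^{-\zeta}\int e^\zeta wg\,dz$, with the following base point.

If $\Re\zeta\to+\infty$ on the real axis, start at the minimum of $\Re\zeta$ on the line
$\Re Z=R$. If there is none, start at the end of the line towards which $\Re\zeta$
decreases.

If $\Re\zeta\to-\infty$, start at $+\infty$ on the real axis. Then $e^\zeta T_jg$ has a
limit at each end of the line towards which $\Re\zeta$ decreases. This limit is $0$, by
the argument of Lemma~\ref{lind}(i). So each such end is also a base point.

In both cases, by Lemma~\ref{lines}(ii), every point of the line is reached from a
base point by a path in the line along which $\Re\zeta$ increases. Hence on the line
\[
|T_jg|\le\|g\|\int_{\Re Z=R}|w\,dz|=o(1)\|g\|,
\]
by Lemma~\ref{slow}(i). The function $T_jg$ has exponential type and is bounded on the
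real axis. By the Phragm\'en--Lindel\"of principle in each quadrant it is bounded, and so
the estimate holds on all of $H$.

{\em Fast exponents.} Choose a Schwartz function $K$ with $\int K(s)e^{-ips}ds=-p$ for
$-1\le p\le N$, and put $Bg(Z)=\int g(Z+is)K(s)\,ds$. The norm of $B$ does not depend on
$R$. On vertical lines $g$ has spectrum in $p\ge0$, with respect to $e^{-ips}$, so
$Bg-dg/dZ$ has spectrum in $p\ge N$. By the Paley--Wiener theorem it is
$O(e^{-N\Re Z})$ for $\Re Z\ge R+1$.

It is therefore enough to solve
\[
V_j=T_jG_j(U,V)\quad(\zeta_j\text{ moderate}),\qquad
V_j=\eta_j\Big(wG_j(U,V)-\frac{dZ}{dz}BV_j\Big)\quad(\zeta_j\text{ fast}).
\]
Since $\|T_j\|$, $\|\eta_j\|$ and $\|U\|$ tend to $0$, the right side is a contraction of a
small ball for large $R$.
\end{proof}

We say that a solution $y$ is {\em prepared} if the following holds. For every $j$ with
$\Re\zeta_j\to+\infty$ and $\Re\zeta_j\prec z$, there is a regular scale
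$\xi\asymp\Re\zeta_j$, $\xi\succ t$, such that $y\in E_0$ at the scale $\xi$. This
property is not affected by adding a germ of positive rate.

\begin{Proposition}\label{one}
Let (\ref{sys}) be a $\cC$-system.

(i) It has a solution in $\cC$.

(ii) Let $y\in\cC$ be a solution and let $\zeta_j$ be moderate with $e^{-\zeta_j}\in\cC$.
For each $C\in\C$ there is a solution $y+e^{-\zeta_j}(C\e_j+o(1))$ in $\cC$.

(iii) If $y$ is a prepared solution, there is a solution $y^*\in\cC$ with
$\rate(y-y^*)>0$.
\end{Proposition}

\begin{proof}
(i) By (S1), assume $\Re\zeta_j\succeq t$. Let $N_0>0$ exceed all finite limits of
$\Re\zeta_j/z$. Take a half-plane $H$ of large indices, with tilt $0$ if $\cC=E_0$ and
with tilt of sign $\pm$ if $\cC=L_0^\pm$. Let $y$ be a solution approximable to order
$N_0$ on $H$. We show that $y\in\cC$.

Let $N\ge N_0$, and let $H'$ be any half-plane in the definition of $\cC$ with large
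enough indices. Lemma~\ref{fixed} gives a solution $y^*$ approximable to order $N$ on
$H'$. Suppose $\rate(y-y^*)<N$, and let $j$ be a leading index. The rate is then less
than $N_0$, so Lemma~\ref{lind}(i) applies to the difference of the approximants on
$H\cap H'$. On each side, the edges of $H\cap H'$ and of $H'$ have the same sign of
$\gamma$. By Lemma~\ref{lines}(i), $\Re\zeta_j\to+\infty$ on both edges of $H'$, as it does
on the real axis. Hence $e^{-\zeta_j}\to0$ on $H'$. By (S2) and Lemma~\ref{fixed} we can
change $y^*$ so as to cancel $j$. After finitely many steps $\rate(y-y^*)\ge N$.

(ii) Apply (i) after (S2).

(iii) Take a solution $y^*\in\cC$. If $\rate(y-y^*)=0$, a leading index $j$ has
$\Re\zeta_j\prec z$. Take an approximant of $y$ of high order at the corresponding scale
$\xi$. By Lemma~\ref{slow}(i) it is holomorphic, and tends to $0$, on all half-planes of
large indices at the scale $z$. As in (i), Lemmas~\ref{lind}(i) and \ref{lines}(i) show
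that $\zeta_j$ is moderate and $e^{-\zeta_j}\in\cC$. Cancel $j$ by (ii) and repeat.
\end{proof}

\begin{Proposition}\label{expand}
Suppose that $a_j\in\cT^\pm$, and that $u$ and the fast $1/a_j$ are small elements of
$\cT^\pm$. Then every prepared solution $y\in E_0$ is a small element of $\cT^\pm$.
\end{Proposition}

\begin{proof}
Replace $u$ and the fast $a_j$ by their terms with $\omega=0$. This changes the fast
exponents by $o(1)$ and gives an $L_0^\pm$-system, which $y$ satisfies up to a positive
rate. By (R1) and Proposition~\ref{one}(iii), that system has a solution
$y_0\in L_0^\pm$ with $\rate(y-y_0)>0$. Let $\Lambda$ be its linearized operator at $y_0$.

Let $\Omega$ be the monoid generated by the exponents $\omega$ in the expansions of $u$
and $a_j$, and by the finite positive limits of $\Re\zeta_j/z$. It is closed and discrete.
Suppose that $V$ is $y_0$ plus a finite sum of terms in $e^{-\omega'z}L^\pm$, with
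$\omega'\in\Omega\setminus\{0\}$, and that $\omega=\rate(y-V)\in(0,\infty)$. It suffices to
show that $\omega\in\Omega$, and that the rate can be increased by adding to $V$ a term in
$e^{-\omega z}L^\pm$.

The error of $V$ in (\ref{sys}) lies in $\cT^\pm$ and has rate $\ge\omega$. By
Proposition~\ref{deriv}(i) it equals $e^{-\omega z}r$ up to a higher rate, where
$r\in L^\pm$, and $r=0$ if $\omega\notin\Omega$. Let $\sigma=\omega z-z/\ell_m$. For large $m$
the equation
\[
\Lambda(e^{-\sigma}v)=-e^{-\omega z}r
\]
is an $L_0^\pm$-system with exponents $\zeta_j-\sigma$. (The condition on linear combinations
holds because the old combinations have only finitely many orders of magnitude, and
$z/\ell_m$ has none of them.) Take a solution $v\in L_0^\pm$, with $v=0$ if $r=0$.

Then $\Delta=y-V-e^{-\sigma}v$ lies in $E_0$, $\rate\Delta\ge\omega$, and
$\rate\Lambda\Delta>\omega$. By (R1), $\Delta$ agrees with an element of $\ker\Lambda$ up to a
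rate $>\omega$. If $\rate\Delta=\omega$, a leading index has $\Re\zeta_j\sim\omega z$, so
$\omega\in\Omega$. In particular $\omega\notin\Omega$ is impossible. By Lemma~\ref{lind}(ii),
$\zeta_j$ is moderate and $e^{-\zeta_j}\in e^{-\omega z}L^\pm$. Proposition~\ref{one}(i) gives
an element $e^{-\zeta_j}(\e_j+\tilde v)$ of $\ker\Lambda$ with $\tilde v\in L_0^\pm$. Use it to
cancel $j$. After finitely many steps the rate exceeds $\omega$.
\end{proof}

\subsection{Main proofs}\label{proofs}

\subsubsection{Formal preliminaries}

A {\em frame} is a group $\M$ of monomials, closed under real powers and of finite
dimension over $\R$, with the following property. It contains a monomial $b_1$, equal to
$x$ or to an iterated logarithm of $x$, such that for $\m\in\M$ all monomials of $\log\m$
lie in $\M\cup\{\log b_1\}$. A frame has a basis $b_1,\dots,b_K$ of infinite monomials with
$\log b_1\prec\dots\prec\log b_K$. Let $\M_k=b_1^\R\cdots b_k^\R$, let $\T_k$ be the field of
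transseries supported in $\M_k$, and put $\D_k=\D\cap\T_k$, so that $\D_0=\R$. The basis can
be chosen with $\log b_k\in\T_{k-1}$ for $k\ge2$; it is then a transbasis \cite{vdH1}.

{\em While a frame is fixed, we take $\log b_1$ as the variable and call it $x$.} This does
not change $\D$, and it makes each $\T_k$ a differential field. Each $f\in\T_k$ is a sum of
{\em homogeneous parts} $f_\alpha b_k^{-\alpha}$ with $f_\alpha\in\T_{k-1}$, of which only
finitely many have $\alpha$ below a given bound. We quote four facts.

\smallskip
(F1) Every finite subset of $\T$ is supported in a frame \cite[Ch.~4]{vdH1}.

(F2) Elements of $\T_k$ have antiderivatives in $\T_k+\R x$ \cite[Chs.~5, 7]{vdH1}.

(F3) A linear differential operator of positive order over $\T_k[i]$ has a nonzero formal
solution $p\exp\int a$ with $p\in\T_k[i][x]$ and $a\in\T_k[i]$ \cite[Ch.~7]{vdH1}. Replacing
$p$ by its leading coefficient in $x$, we see that the operator has a right factor of order
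one over $\T_k[i]$.

(F4) The fields $\T_k\subset\T$ are elementary extensions of the o-minimal structure
$\R_{\rm an}$, the real field with restricted analytic functions. Its definable functions
are given piecewise by terms in these functions, the field operations and roots \cite{DMM}.

\begin{Lemma}\label{formal}
(i) $f\in\D$ if and only if, for some $r$, the point $(f,f',\dots,f^{(r)})$ lies in an
$\R_{\rm an}$-definable set of dimension $\le r$. Each finite subset of $\D_k$ lies in the
fraction field of $\R\{Y\}$, for some solution $Y$ of a system (\ref{ode}) with components
in $\D_k$.

(ii) $\D$ is closed under composition and inversion. It contains every element of $\T$
which is differentially algebraic over $\D$.

(iii) If $f\in\D_k$, then its monomials, its homogeneous parts and its purely infinite part
belong to $\D$.
\end{Lemma}

\begin{proof}
(i) If $f\in\D$, all its derivatives are definable from one finite tuple $Y$. This gives the
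relation. Conversely, a relation makes some $f^{(j)}$ a term in $f,\dots,f^{(j-1)}$. Let $e$
range over these derivatives and the values of all subterms. Form $Y$ from the
infinitesimals $1/e$, for $e$ infinite, and $e-c$ with $c\in\R$, for $e$ bounded. By the chain
rule, the fraction field of $\R\{Y\}$ is closed under differentiation. If $f\in\T_k$, then $Y$
lies in $\T_k$. Tuples for several elements can be concatenated.

(ii) For $f\circ g$ use the tuples $Y_f\circ g$ and $Y_g$. For the inverse $h$ of $g$ use
$Y_g\circ h$ and $1/h$. If $f$ is differentially algebraic over $\D$, all its derivatives are
definable from finitely many elements, so (i) applies.

(iii) First let $f=f_0+O(b_k^{-\delta})$, with $f_0\in\T_{k-1}$ and $\delta>0$. Take $X$ of
dimension $\le r$ containing $(f,\dots,f^{(r)})$. The distance from $(f_0,\dots,f_0^{(r)})$ to
$X$ belongs to $\T_{k-1}$ and is $O(b_k^{-\delta/2})$. So it is zero. The closure of $X$ has
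dimension $\le r$, and thus $f_0\in\D$.

Now use induction on $k$. Let $\m$ be the leading monomial of any nonzero $f\in\D_k$. For
some $c$ we have $\log|f|-cx\in\D_k$. Its part of degree $0$ in $b_k$ lies in $\D_{k-1}$, by the
first step, and has purely infinite part $\log\m-cx$. Hence $\m\in\D$. The first step applied
to $f/\m$ shows that the first homogeneous part of $f$ is in $\D$. By induction so are its
monomials. Subtract it and repeat. The purely infinite part of $f$ is the sum of finitely many
homogeneous parts and of the purely infinite part of $f_0$.
\end{proof}

By (iii), $\M\cap\D$ is again a frame. From now on all frames are contained in $\D$.

\subsubsection{The induction}

Fix a frame. For $k\ge1$ write $b=b_k$ and $t=\log b$. Once a transseries has been summed, we
use the same letter for its sum when no confusion is possible. A germ is {\em $k$-admissible} if
\begin{itemize}
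\item at every scale $z\in\M_k$ with $z\succ t$, it is balanced, and small in $\cT^+$ and in $\cT^-$;
\item it is holomorphic, and tends to $0$, in some half-strip $|\Im t|<\delta$, $\Re t$ large.
\end{itemize}
These germs are closed under conjugation and under convergent series without constant term. We
construct $\cS$ on $\D_0\subset\D_1\subset\cdots$ so that the following holds.

\smallskip
$(I_k)$ {\em On $\D_k$, $\cS$ is an embedding of ordered differential fields over $\R$ and commutes
with convergent series. We have $\cS\m=\exp\cS\log\m$ for $\m\in\M_k$, where $\cS x=x$. The sums of
infinitesimals are $k$-admissible.}

\smallskip
Assume this for the indices below $k$. Put $\cS b^\alpha=e^{\alpha\cS t}$. This defines $\cS$ on the
{\em finite sums} $\sum f_\alpha b^{-\alpha}$ with $f_\alpha\in\D_{k-1}[i]$. The terms of such a sum have
different orders of magnitude. So the real finite sums and $x$ generate a Hardy field of finite rank
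(finitely many comparability classes).

Let $\cH$ be the closure of this field under real algebraic extensions and equations $y'=A(y)$. It is a
Hardy field by Singer's theorem (see \cite[\S1]{ADH2}). Extensions of finite transcendence degree keep
the rank finite, and in finite rank each infinite germ dominates an iterated logarithm \cite{Ro}. Hence
$\cH$ satisfies the assumptions of \S\ref{tech} at each scale in $\M_k$.

\begin{Lemma}\label{reg}
(i) Let $j\le k$ and $z\in\M_j\setminus\M_{j-1}$, $z\succ1$. Every nonzero germ
$cx+\sum f_\alpha b_j^{-\alpha}$, with $c\in\C$ and finitely many $f_\alpha\in\D_{j-1}[i]$, is regular at the
scale $z$. This includes every purely infinite element of $\D_k[i]+\C x$ which is $O(z)$.

(ii) Finite sums are balanced at all $z\in\M_k$ with $z\succ t$. Infinitesimal finite sums are
$k$-admissible.
\end{Lemma}

\begin{proof}
(i) The case $j=1$ is clear; use induction on $j$. Let $t_0=\log b_{j-1}$, and write a nonzero
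$f\in\D_{j-1}$ as $c\m(1+\epsilon)$. By induction and $(I_{j-1})$, $f(t_0+s)=O(f(t_0))$ for $s$ in a fixed
complex disc. By Cauchy's estimate, $f(t_0+s)/f(t_0)\to1$ uniformly as $s\to0$.

This applies to $d\tau/dt_0$, which is an infinite element of $\D_{j-1}$. So discs of any fixed radius in
$\tau$ correspond to neighbourhoods in $t_0$ of diameter tending to $0$. Hence $f$ is regular with $r=0$.
Since $d\log b_j/d\tau$ and $dx/d\tau$ are bounded elements of $\D_{j-1}$, the germs $b_j$ and $x$ are
regular too. The terms of the given sum have different orders of magnitude, so it is regular. Finally,
a monomial with $1\prec\m\preceq z$ lies in $\M_j$.

(ii) Let $z\succ t$. By (i) and Lemma~\ref{slow}, the monomials of $\M_k$ lie in $L^+\cap L^-$, and the
infinitesimal ones lie in $L_0^+\cap L_0^-$. An infinitesimal $f\in\D_{k-1}$ is small and balanced, by
$(I_{k-1})$ if $z\in\M_{k-1}$ and by (i) otherwise. Finite sums are polynomials in such elements. For an
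infinitesimal sum only infinitesimal ones are needed, with no constant term. The half-strip condition is
(i) for $z=b$.
\end{proof}

\begin{Proposition}\label{balance}
Consider a system
\begin{equation}\label{normal}
\frac{dv_j}{dt}+\frac{d\zeta_j}{dt}v_j=e^{-t}G_j(u,v),
\end{equation}
where the $G_j$ are convergent, $u$ is $k$-admissible, and the $\zeta_j\in\D_k[i]+\C x$ are purely infinite.
Assume for each $j$ that $\Re\zeta_j\to-\infty$ or $\Re\zeta_j/t\to+\infty$. Then the difference of two
distinct solutions has finite positive rate at some scale $z\in\M_k$, $z\succ t$. There is exactly one
$k$-admissible solution.
\end{Proposition}

\begin{proof}
Let $z_1\prec\dots\prec z_p$ be the leading monomials of the positive $\Re\zeta_j$. By (R2), a nonzero
difference of solutions has finite positive rate at one of the $z_i$, and at no other scale in $\M_k$.
Uniqueness follows from Proposition~\ref{deriv}(iii).

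Let $z\in\M_k$, $z\succ t$. By Lemma~\ref{reg}, in the variable $z$ the system is an $E_0$-system (\ref{sys}).
It satisfies the hypotheses of Proposition~\ref{expand} for both signs, and $u,a_j,w$ are balanced.

{\em Claim. If a solution $y$ lies in $E_0$ at all $z_i\prec z$, there is a solution $y^*$, small and balanced
at $z$, such that $y-y^*$ has positive rate at $z$.}

The solution $y$ is prepared. Proposition~\ref{one}(iii) gives $y^*\in E_0$, which is small in both $\cT^\pm$ by
Proposition~\ref{expand}. Apply $D$ to (\ref{sys}). We find that $Dy^*$ solves the linearized system modulo flat
germs. Suppose it is not flat, and let $\omega>0$ be its rate. By (R1) and (R2) it has a leading index $j$, with
coefficient $C\ne0$. As $Dy^*\in E_0$, Lemma~\ref{lind}(ii) shows that $\zeta_j$ is moderate and
$e^{-\zeta_j}\in E_0$. Proposition~\ref{one}(ii) gives a solution
\[
y^{**}=y^*+e^{-\zeta_j}\big(-\omega^{-1}C\e_j+o(1)\big)\in E_0,
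\]
which again lies in $\cT^+\cap\cT^-$. By Proposition~\ref{deriv}(iii), $Dy^{**}=Dy^*+\omega(y^{**}-y^*)$ up to a
rate $>\omega$. This cancels $j$ in $Dy^*$. Finitely many steps prove the claim.

Start with any solution and apply the claim at $z_1,\dots,z_p$ in turn. Each correction is flat at the earlier
scales. We obtain a solution $y$ which is small and balanced at all $z_i$. At any other $z$, the difference $y-y^*$
in the claim must be flat. So $y$ is small and balanced there too.

For the half-strip, take $z=b^A$ with $A$ so large that all $a_j$ are $O(|z|^{-1/2})$ on strips. Let $V$ be an
approximant of $y$ of order $1$. Its error in (\ref{sys}) is holomorphic and bounded in a small sector about the real
axis, and has positive rate. By the two-constants theorem the error is $O(e^{-c|z|})$ in a smaller sector. The
Lipschitz constant of the system tends to $0$. So Gronwall's inequality on the arcs $|z|=$ const continues $y$ to that
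sector, with $y-V\to0$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{main}}

For $f\in\D_k[i]$ let $f_{\le M}=\sum_{\alpha\le M}f_\alpha b^{-\alpha}$. This is a finite sum, by Lemma~\ref{formal}.
Call $(f,\varphi)$ a {\em pair} if $b^M(\varphi-\cS f_{\le M})$ is $k$-admissible for all $M$. It suffices to check this
for arbitrarily large $M$. If $f\prec1$, then $\varphi$ is $k$-admissible. If $f\ne0$, then $\varphi$ is asymptotic to the
sum of the first homogeneous part of $f$.

Pairs form a ring, which contains $(f,\cS f)$ for each finite sum $f$. Pairs with $f\prec1$ can be substituted in a
convergent series $A$. To see this, expand $A$ about the parts $f_0\in\D_{k-1}[i]$ to a high order $m$. The Taylor
coefficients are handled by $(I_{k-1})$. The remainder is $b^{-m\delta}$ times an admissible germ, with $\delta>0$
independent of $m$. In particular, pairs with $f\ne0$ are invertible.

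\begin{Lemma}\label{real}
Let $Y$ be a solution of (\ref{ode}) with components in $\D_k$. There is exactly one germ solution $\varphi$ of the same
system such that all $(Y_j,\varphi_j)$ are pairs. It is real.
\end{Lemma}

\begin{proof}
Write the system as $dY/dt=F(Y)$, with $F=(dx/dt)P/Q$, and let $J$ be the Jacobian of $F$ at $Y$. By cyclic vectors and (F3),
the system $dh/dt=Jh$ can be made triangular over $\D_k[i]$. Here we use that the coefficient of a first order factor solves
a Riccati equation, so its real and imaginary parts are in $\D$. A diagonal change by powers of $b$ makes the off-diagonal
entries as small as we like. Integrate the diagonal by (F2), and absorb the exponentials of the bounded parts. We obtain an
invertible matrix $\Pi$ with
\[
\Pi^{-1}(J\Pi-d\Pi/dt)=-{\rm diag}(d\zeta_j/dt)+O(b^{-2}),
\]
where the $\zeta_j\in\D_k[i]+\C x$ are purely infinite. The relation survives truncation of $\Pi$ at a high order, so we
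may assume that its entries are finite sums.

For large $M$ put $\tilde Y=Y_{\le3M}$ and substitute
\begin{equation}\label{subst}
\varphi=\tilde Y+h,\qquad h=b^{-M}\Pi v .
\end{equation}
The constant and linear terms of the equation for $v$ are germs of pairs, since they are obtained from finite sums by the
operations above. Formally the constant term is $O(b^{C-2M})$, with $C$ independent of $M$. The linear term is
$-{\rm diag}(d\zeta_j/dt-M)+O(b^{-2})$. The Taylor remainder of $F$ is a sum of terms $c\,h_ih_j$ times convergent series in
$\tilde Y$, $h$ and $h/Q(\tilde Y)$, where $c$ is the germ of a pair and $c=O(b^C)$. It contributes coefficients
$O(b^{C-M})$, after increasing $C$.

So for large $M$ we obtain a system (\ref{normal}) with exponents $\zeta_j-Mt$, which satisfy the hypothesis of
Proposition~\ref{balance}. Its admissible solution defines a germ $\varphi_M$. If $M'$ is much larger than $M$, then
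$\varphi_{M'}$ has admissible coordinates $v$ in (\ref{subst}). Hence $\varphi_{M'}=\varphi_M$, and the components of this germ
form pairs with $Y$. Conversely, any solution forming pairs with $Y$ has admissible $v$. This gives uniqueness, and reality
follows by conjugation.
\end{proof}

We claim that $A(Y)=0$ implies $A(\varphi)=0$, for convergent $A$. The series vanishing at $Y$ form an ideal, which is
finitely generated and stable under $P\cdot\nabla$. So a column $\mathbf A$ of generators satisfies
$P\cdot\nabla\mathbf A=B\mathbf A$ for a convergent matrix $B$. Append to (\ref{ode}) the equations $Q(Y)g'=B(Y)g$. Both
$(\varphi,0)$ and $(\varphi,\mathbf A(\varphi))$ solve the enlarged system and form pairs with $(Y,0)$. By Lemma~\ref{real},
$\mathbf A(\varphi)=0$.

Therefore $A(Y)\mapsto A(\varphi)$ defines an embedding of the fraction field of $\R\{Y\}$. It preserves derivatives. It
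preserves signs, since its graph consists of pairs. Applying Lemma~\ref{real} to concatenated systems shows that these
embeddings agree with each other, and with $\cS$ on $\D_{k-1}$ and $b^\R$. Any finite set of infinitesimals in $\D_k$ can be
included in $Y$. Thus $(I_k)$ holds.

Property (iii) holds within the frame. Indeed, let $f$ be nonconstant and let $k$ be minimal with $f\in\D_k$, so that
$z\succ\log b_k$. Write $f=c\m(1+\epsilon)$. If $z\in\M_k$ use $(I_k)$, and otherwise use Lemma~\ref{reg}(i). The same argument
shows that
\begin{equation}\label{small}
\text{in (iii), $\cS f$ is small whenever $f\prec1$.}
\end{equation}

\begin{Lemma}\label{differ}
Let $\cS'\ne\cS$ be another embedding of $\D_K$ into germs, as an ordered differential field over $\R$. Assume that it commutes
with convergent series, and that $\cS'\m=\exp\cS'\log\m$ on $\M$, with $\cS'x=x$. Then there are $k$, $f\in\D_k$ and $z\in\M_k$,
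$z\succ\log b_k$, such that $\cS'z=\cS z$ and $\cS'f-\cS f$ has finite positive rate at this scale.
\end{Lemma}

\begin{proof}
Let $k$ be minimal such that the maps differ on $\D_k$. They agree on finite sums. Take a solution $Y$ of (\ref{ode}) in $\D_k$
with $\cS'Y\ne\cS Y$. Through (\ref{subst}), both germs give solutions of (\ref{normal}) tending to $0$. Apply the first
assertion of Proposition~\ref{balance}. As $b^{\pm M}$ and $\Pi^{\pm1}$ are subexponential in $z$, some component $f$ of $Y$ has
the required property.
\end{proof}

By Proposition~\ref{deriv}(iii), such an $\cS'$ cannot satisfy (iii). So the map constructed for a frame restricts to the map
constructed for any smaller frame. By (F1) these maps define $\cS$ on $\D$, and $\cS$ is unique. Commutation with $\exp$ follows
by splitting $f$ into its purely infinite, constant and infinitesimal parts. \qed

\subsubsection{Proof of Theorem~\ref{comp}}

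The map $\cS'f=\cS(f\circ g)\circ(\cS g)^{-1}$ satisfies (i) and (ii) of Theorem~\ref{main}. Suppose it differs from $\cS$. Choose
a frame on which it does, and take $k,f,z$ from Lemma~\ref{differ}. Write $\cS f=F\circ\cS z$; then $F$ is balanced.

Let $\tilde z$ be the leading monomial of $z\circ g$. We work at the scale $s=\cS\tilde z$, and a prime now means $d/ds$. Put
\[
G=\cS(z\circ g)=\cS z\circ\cS g,\qquad W=\cS(f\circ g),\qquad \Delta=W-F\circ G .
\]
Then $\Delta$ has finite positive rate. We compute $D\Delta$.

For a monomial $\m$ let $\omega(\m)=-\lim(\log\m)/\tilde z$. Let $\mathcal O$ be the ring of transseries all of whose monomials have
$\omega(\m)\in[0,\infty]$. For $h\in\mathcal O$ let $h_\omega$ be the part with $\omega(\m)=\omega$. Put
$\hat Dh=\sum_{\omega<\infty}\omega h_\omega$. Modulo the monomials with $\omega=\infty$, this is a derivation commuting with
infinite sums.

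Let $h\in\mathcal O\cap\D$. Expanding in a frame containing $h$ and $\tilde z$, we see that the finite $\omega$ which occur form a
closed discrete set. Repeated use of Lemma~\ref{formal}(iii) gives $h_\omega\in\D$. Let $\m$ be a monomial of $h_\omega$. Then
$\cS(h_\omega/\m)$ is balanced by Theorem~\ref{main}(iii), and $e^{\omega s}\cS\m\in L^+\cap L^-$ by Lemmas~\ref{reg}(i) and
\ref{slow}(ii). Hence
\begin{equation}\label{euler}
\cS h\in\cT^+\cap\cT^-,\qquad D\cS h\sim\sum_\omega\omega\,\cS h_\omega .
\end{equation}
By (\ref{small}), $\cS h$ is small if $h\prec1$. For large $m$, the germ $\nu_m^{-1}\,d(G/s)/d\log s$ is the sum of an infinitesimal
element of $\D$. So Lemma~\ref{chain} applies with both signs. Since $DF=0$, it gives
\begin{equation}\label{c1}
D(F\circ G)=(F'\circ G)\,DG .
\end{equation}

On the formal side, $\T_k\circ g\subset\mathcal O$ because $z\succ\log b_k$. We claim that, with $x=\log b_1$,
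\begin{equation}\label{fchain}
\hat D(h\circ g)=\Big(\frac{dh}{dx}\circ g\Big)\hat D(x\circ g)\qquad(h\in\T_k).
\end{equation}
A positive unit of $\mathcal O$ has the form $e=c\m(1+\epsilon)$ with $\log\m\prec\tilde z$. Then $\hat D\m=\hat D\log\m=0$, so
$\hat De=e\,\hat D\log e$. Thus (\ref{fchain}) for $\log b_j$ implies it for the powers of $b_j$. By products and infinite sums it
extends from $\T_{j-1}$ to $\T_j$. This proves the claim by induction.

Apply (\ref{fchain}) to $f$ and to $z$, and use (\ref{euler}). We get $DW=(W'/G')DG$. Subtracting (\ref{c1}),
\[
D\Delta=\Delta'\,DG/G' .
\]
Since $DG$ has positive rate, $\rate D\Delta>\rate\Delta$. This contradicts Proposition~\ref{deriv}(iii). \qed

\medskip
{\em Proof of Corollary~\ref{hardy}.} The fields $\D$ and $\T^{\rm da}$ are closed under composition and inversion, and each contains
all elements of $\T$ which are differentially algebraic over it. The field $\T$ has the intermediate value property
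\cite[Ch.~9]{vdH1}, so they have it too. Theorems~\ref{main} and \ref{comp} transfer these properties to the sums. We note that every
differentially algebraic logarithmic-exponential series is grid-based, by \cite{vdH1} and \cite[Theorem~16.0.3]{ADH1}. So our
$\T^{\rm da}$ is the field of \cite{ADH2}. \qed

\medskip
{\em Proof of Remark~\ref{costin}.} Let $y^\pm(C)=\sum_{j\ge0}C^je^{-jx}y_j^\pm$ be the lateral sums of the transseries in which only the
constant attached to $\lambda_1$ is nonzero. We label them so that $y_j^\pm\in L^\pm$. By \cite[Theorems~3 and 4]{Co} these series
converge, and the balanced sum is $y(C)=y^+(C+c)=y^-(C-c)$, where $\pm2c$ is the Stokes constant. Hence
$D^\pm y(0)=\pm c\,\partial_Cy(0)$, and $y(0)$ is balanced at the scale $x$. Two distinct solutions asymptotic to $\tilde y_0$ differ by a
germ of finite positive rate \cite[\S2.2.1]{Co}. So $y(0)=\cS\tilde y_0$ by Proposition~\ref{deriv}(iii). \qed

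\subsection{Appendix}

\subsubsection{Proof of Lemma~\ref{lines}}\label{app1}

(i) Take the upper sign. Let $B=\log\zeta$ and $\rho=\Re\tau$, and let $\Phi(\rho)$ be the value of $\Re\zeta$ on the curve. Since
$\zeta\succeq\tau$, on the real axis $\Re B'$ is positive and $\succeq1/\rho$, while $\Im B'\prec1/\rho$. By Lemma~\ref{strip},
$B'\sim\Re B'(\rho)$ on strips. By (\ref{taylor}) there is $h\in\cH$ with
\[
\Re\zeta(\rho+i\pi/2)/|\zeta(\rho)|=h+O(\rho^{-10}).
\]
If $h\not\to0$, then $\Phi\sim|\zeta|h$ and we are done. Otherwise $\zeta/|\zeta(\rho)|\to\pm i$ near the curve, and
\begin{equation}\label{phi}
\Phi/|\zeta(\rho)|=h\mp\gamma\,\Re B'(\rho)\,(1+o(1))+O(\rho^{-10}).
\end{equation}
Apply (\ref{gap}) to $h/\Re B'$. For large $n_0$, one of the first two terms dominates, and it is the same one for all curves. If it is
the first, $\Phi\sim|\zeta|h$. If it is the second, apply (\ref{gap}) to $1/(|\zeta|\Re B')$. Then $|\Phi|$ tends to $0$ for all curves or to
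$\infty$ for all curves, and the sign of $\Phi$ is that of $\mp\gamma$. This proves (i). In every case $|\Phi|\ge\rho^{-4}|\zeta|$.

\smallskip
(ii) Put $\sigma=\log Z=\tau+p(\tau)$ and $\kappa=\log(d\zeta/dZ)$. Let $\beta_\pm$ be the value of $\Im\kappa$ on $\Im\sigma=\pm\pi/2$.

{\em Step 1: $\sin\beta_\pm$ has constant sign, and $\beta_\pm'=o(\sin\beta_\pm)$.}
Call a smooth germ {\em tame} if it is bounded with all its derivatives and, for each $m$, is within $O(\rho^{-m})$ of an element of $\cH$.
By interpolation these approximations can be differentiated. So a tame $f$ with $|f|\ge\rho^{-C}$ has constant sign and satisfies $f'=o(f)$.

On the upper curve, $\gamma=-\Im p(\rho+i\pi/2+i\gamma)$. Iterating this equation and using (\ref{taylor}), we see that $\gamma$ is tame. Hence
so are $\Phi/|\zeta(\rho)|$, $\Phi'/|\zeta(\rho)|$ and $|d\zeta/d\rho|^2/|\zeta(\rho)|^2$, where $d/d\rho$ is taken along the curve. The last of
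these is $\succeq\rho^{-2}$.

If $\Phi$ has a finite nonzero limit, then by the proof of (i) this limit is the same for all upper curves. For this step we subtract it
from $\zeta$, which does not change $\kappa$. Now $|\Phi|$ tends to $0$ or $\infty$, and still $|\Phi|\ge\rho^{-4}|\zeta|$. A close approximation of
$\Phi$ in $\cH$ then has logarithmic derivative $\succ\rho^{-2}$. Therefore $|\Phi'|\ge\rho^{-6}|\zeta|$. Since
$\sin\beta_+=-\Phi'/|d\zeta/d\rho|$, this germ has constant sign and its logarithmic derivative tends to $0$. Also $\beta_+'\to0$. The assertion
follows, and the lower curve is treated in the same way. We may parametrize by $\Re\sigma$, since $d\Re\sigma/d\rho\to1$.

{\em Step 2: $d\kappa/d\sigma\sim-\mu(\Re\sigma)$ on strips, for a positive $\mu\in\cH$.}
We have $p'=\nu_n+O(\tau^{-2})$. Hence on the real axis
\[
d\kappa/d\tau=\big(\log|d\zeta/dz|\big)'-\nu_n+o(\nu_n)
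\]
for large $n$, because $(\arg d\zeta/dz)'$ is integrable. If $d\zeta/dz\to0$, the first term is negative and dominates. Otherwise it is
integrable and $o(\nu_n)$. Lemma~\ref{strip} gives the assertion. By Cauchy's estimate, $d^2\kappa/d\sigma^2=o(\mu)$. Moreover
\begin{equation}\label{range}
\Im\kappa=\alpha-(1-r)\Im\sigma+o(1)
\end{equation}
for a constant $\alpha$, where $r=\lim B'\in[0,1]$.

{\em Step 3: the critical points.} From here on a prime on $\kappa$ means $d/d\sigma$. On the line $Z=R+is$, write $\sigma=\rho+i\phi$. The
critical points of $\Re\zeta$ are the points where $\Im\kappa\in\pi\mathbb Z$. We have
\begin{equation}\label{cross}
|Z|\,\frac{d\,\Im\kappa}{ds}=\cos\phi\,\Re\kappa'+\sin\phi\,\Im\kappa' .
\end{equation}
Consider a critical point with $\phi=\pi/2-\delta\ge0$. By Step 2, $|\sin\beta_+(\rho)|\le2\mu\delta$. By Step 1,
$\Im\kappa'=\beta_+'(\rho)+o(\mu\delta)=o(\mu\delta)$. As $\cos\phi\ge2\delta/\pi$, (\ref{cross}) is negative. The same holds for $\phi\le0$. So
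each multiple of $\pi$ is crossed at most once, and downwards.

By (\ref{range}), two crossings require $r=0$ and $\alpha\in\pi/2+\pi\mathbb Z$. The levels crossed are then $\alpha\pm\pi/2$. Steps 1 and 2 give
$\beta_->\alpha+\pi/2$ and $\beta_+<\alpha-\pi/2$ for all large $\rho$. But in this case $\zeta$ is asymptotically imaginary, so
$\zeta\succ\Re\zeta\succeq\tau$ and $|d\zeta/d\tau|\to\infty$. As in Step 2, $\kappa'+1\sim(\log|d\zeta/d\tau|)'(\rho)>0$ on strips. This gives
$\beta_--\beta_+<\pi$, a contradiction.

Finally, a critical point is a minimum if $d\zeta/dZ>0$ there, and a maximum if $d\zeta/dZ<0$. This settles the case $\zeta\asymp z$. Let
$\zeta\prec z$. A minimum makes $e^{-\zeta}$ bounded on the line. As it has minimal type, it is then bounded on $H$, so $\Re\zeta\to+\infty$ on the
real axis. For a maximum use $e^\zeta$. \qed

\subsubsection{Proof of Lemma~\ref{watson}}\label{app2}

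We may assume $f\in L_0^+$ and $\rate f>c>0$. Fix $N>c$ and a large $n$. Take approximants $F_0,F_1$ of order $N$ on the half-planes of index $n$
and tilts $0$ and $\theta_n$. Let $U_0$ be the upper half of the first and $U_1$ the lower half of the second, both restricted to $|z|\ge R_1$ with
$R_1$ large. Put $W=z\exp(-1/\ell_n+i\theta_n/2)$. On the two outer edges, $\Re W\le-c_1|z|\,\theta_n(|z|)$. For $0<p<N$ define
\[
\psi(p)=\sum_{j=0,1}\int_{\partial U_j}F_j\,e^{pW}dW ,
\]
where the two integrals along the real axis are combined. This converges, since $\rate(F_0-F_1)\ge N$.

For $p<c$, the function $W^2F_je^{pW}$ is bounded on $\partial U_j$, hence on $U_j$. So $\psi(p)=0$ by Cauchy's theorem. The real axis and the arcs
contribute to $\psi$ a function analytic on $(0,N)$. On compact subintervals, the $m$-th derivative of the contribution of the edges is at most
\[
C^{m+1}\int_{R_1}^\infty s^me^{-c_2s\theta_n(s)}ds\le C_1^{m+1}\big(m/\theta_n(m)\big)^m
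\]
for large $m$. Since $\sum_m\theta_n(m)/m=\infty$, the Denjoy--Carleman theorem gives $\psi=0$ on $(0,N)$.

Let $W_1$ be the image of an interior point $z_1$ of $U_0$. For $p<c$, Cauchy's formula reads
\[
2\pi i\,F_0(z_1)=\sum_{j=0,1}\int_{\partial U_j}F_j\,\frac{e^{p(W-W_1)}}{W-W_1}\,dW .
\]
The $p$-derivative of the right side is $e^{-pW_1}\psi(p)=0$. So the formula holds for all $p\in(0,N)$. Let $z_1$ approach a large real point. On the
real axis the density $(F_0-F_1)e^{pW}$ and its derivative decay exponentially, so its Cauchy integral stays bounded. Thus $\rate F_0\ge p$ for every
$p<N$. It follows that $\rate f\ge N$, and $N$ was arbitrary. \qed

\end{document}
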